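\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\VV}{{\mathcal{V}}}
\newcommand{\EE}{{\mathcal{E}}}
\newcommand{\bdy}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Volume and Heegaard diagrams]{Volume and Heegaard diagrams \\ of knots and 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a sharp upper bound on the hyperbolic volume of a link complement or a closed 3--manifold in terms of the intersection pattern of a Heegaard diagram. It implies that a nonzero Heegaard Floer chain complex has at least $\exp(4\vol/\pi^3)$ generators. For the proof, we extend Perelman's volume inequality to cone metrics whose angles may exceed $2\pi$, provided the singular locus is calibrated by a map to the circle.
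\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The volume of a hyperbolic link is determined by any diagram of the link, but it is hard to read off. Lower bounds are known when the diagram is special. Lackenby treated alternating diagrams \cite{lackenby}, Futer, Kalfagianni, and Purcell treated semi-adequate ones \cite{fkp}, and Bartholomew, McQuarrie, Purcell, and Weser extended their estimates to homogeneously adequate diagrams \cite{bmpw}. The last paper raises the question of whether this class contains every hyperbolic link. In their strongest form, these bounds rest on Perelman's inequality between volume and scalar curvature \cite{ast}.

Upper bounds apply more widely. Most are proved by counting cells and straightening them. Examples are the bound by twist number \cite{lackenby}, and Cooper's bound $\pi\sum(n_j-2)$ for a closed manifold whose group has relators of lengths $n_j$ \cite{cooper}. For planar link diagrams, Adams gave a bound by regular ideal bipyramids, which is logarithmic in the sizes of the faces \cite{adams}. To go further, one would like to use the fact that dihedral angles around an edge add up to $2\pi$. The obstacle is that straightened cells may overlap, so that the angles only add up to a multiple of $2\pi$.

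Here we overcome this obstacle for Heegaard diagrams. Given a diagram $H$, assign a non-negative angle $\theta_x$ to each intersection point $x$, so that the angles along every curve add up to $\pi$. Let $\Lambda$ be the Lobachevsky function. Our main result, Theorem~\ref{thm:main}, states that if such an assignment exists, then a hyperbolic manifold $X$ presented by $H$ satisfies
\begin{equation}\label{eqn:intro}
\vol(X)\;\leq\;\max_\theta\; 2\sum_x \Lambda(\theta_x).
\end{equation}
Nothing is assumed about the position of $H$ in the hyperbolic metric. Equality holds for diagrams of the Whitehead link exterior and all its finite covers.

Heegaard diagrams are a natural setting for two reasons. First, they include all connected planar link diagrams, adequate or not, and they describe all closed 3--manifolds. For the group presentations they define, \eqref{eqn:intro} replaces Cooper's linear bound by $2\pi\sum\log n_j$. Second, they define Heegaard Floer homology \cite{os:closed, os:links}, and the angle assignments above are the convex combinations of Floer generators, scaled by $\pi$. We deduce that if a diagram of a closed hyperbolic manifold or a hyperbolic link has $N\geq1$ generators, then
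\[ \vol\;\leq\;\frac{\pi^3}{4}\,\log N. \]
The constant does not depend on the genus. For strong L--spaces and $(1,1)$--knots, the bound passes from the chain complex to its homology. These are upper bounds on volume, and they do not settle the question of \cite{bmpw}.

The optimal angles in \eqref{eqn:intro} define a hyperbolic cone metric, with cone angles on both sides of $2\pi$. Angles above $2\pi$ put it outside the reach of the usual comparison theorems. We show that nevertheless
\begin{equation}\label{eqn:introcone}
\vol(M)\;\leq\;\Vol(M,g)+\tfrac12\sum_i \ell_i\,(\Theta_i-2\pi)
\end{equation}
for a cone metric $g$ of curvature at least $-1$, whenever a 1--Lipschitz map to a circle is locally isometric on the singular curves. Here $\ell_i$ and $\Theta_i$ are their lengths and cone angles. See Theorem~\ref{thm:cone}.

Several ingredients come from earlier work. Maximizing over angles is the method of Casson and Rivin \cite{rivin}. For planar diagrams, our linear conditions appear in Yokota's study of the Kashaev invariant \cite{yokota}. For hyperbolic cone metrics, the right side of \eqref{eqn:introcone} is the Regge action \cite{regge}. Rudd recently used metrics of scalar curvature $-6$ to bound volumes of mapping tori from above \cite{rudd}, improving \cite{km}. Our gradient estimates follow Bartnik \cite{bartnik}, and our use of level sets is close to Stern's \cite{stern}. The main new step is a deformation of the metric, directed by a maximal hypersurface in a Lorentzian product, along which the Einstein--Hilbert action can be bounded above.

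\subsection{Organization}

Section~\ref{sec:diagrams} contains the definitions, and builds a cone metric out of ideal pyramids. Section~\ref{sec:maximal} collects estimates for maximal hypersurfaces. We prove \eqref{eqn:introcone} and \eqref{eqn:intro} in Section~\ref{sec:cone}. Section~\ref{sec:applications} gives applications to Floer complexes, link diagrams, and drilling.

\section{Properties of Heegaard Diagrams}\label{sec:diagrams}

This section reduces the problem to a convenient class of diagrams, and puts a geometric structure on each of them.

All 3--manifolds are orientable. If $X$ is compact and $\bdy X$ is a possibly empty union of tori, then $\vol(X)$ denotes its simplicial volume, scaled to agree with hyperbolic volume when $X$ is hyperbolic. It vanishes for Seifert fibered spaces. It is additive under connected sum and under gluing along incompressible tori, and subadditive under gluing along arbitrary tori \cite{gromov, soma, thurston}. We write $\Vol$ for Riemannian volume and $R$ for scalar curvature.

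\begin{theorem}[Perelman; see Section~3 of \cite{ast}]\label{thm:perelman}
If $(M,g)$ is a closed Riemannian 3--manifold with $R\geq-6$, then $\vol(M)\leq\Vol(M,g)$.
\end{theorem}

\begin{define}\label{def:diagram}
A \emph{Heegaard diagram} $H=(\Sigma,\alpha,\beta)$ is a closed connected oriented surface with two transverse embedded multicurves. It presents the manifold $X(H)$ obtained from $\Sigma\times[-1,1]$ by attaching 2--handles along $\alpha\times\{-1\}$ and $\beta\times\{1\}$. We attach no 3--handles, so the lower and upper boundaries $\bdy_-X$ and $\bdy_+X$ are both nonempty.

We call $H$ \emph{toral} if $\bdy X(H)$ consists of tori and every embedded 2--sphere in $X(H)$ is null-homologous.
\end{define}

For example, $H$ is toral if $X(H)$ is a finite volume hyperbolic manifold. Closed manifolds and knots are brought into this setting in Corollary~\ref{cor:floer}.

If $H$ is toral, then $X=X(H)$ has no $S^2\times S^1$ summand, and all of $\bdy X$ lies in one prime summand. That summand is not a solid torus, so $\bdy X$ is incompressible. Hence the double $DX$ contains no nonseparating sphere, and $\vol(DX)=2\vol(X)$.

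\begin{define}\label{def:angles}
A \emph{generator} of $H$ is a subset of $\alpha\cap\beta$ containing exactly one point of each curve. Let $N(H)$ be the number of generators. An \emph{angle assignment} is a function $\theta\colon\alpha\cap\beta\to[0,\pi]$ whose sum along each curve is $\pi$. Each generator gives one, with values $0$ and $\pi$. When $N(H)\geq1$, set
\[ \VV(\theta)=2\sum_x\Lambda(\theta_x), \qquad \VV(H)=\max_\theta\VV(\theta), \]
where $\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du$.
\end{define}

\begin{define}\label{def:reduced}
A diagram with a generator is \emph{reduced} if $\alpha\neq\emptyset$, each $\alpha$--curve contains at least three intersection points, and each nonempty proper subset $A$ of the $\alpha$--curves meets more than $|A|$ of the $\beta$--curves.
\end{define}

\begin{lemma}[Reduction]\label{lemma:reduction}
If $\vol(X(H))\leq\VV(H)$ for all reduced toral diagrams, then the same holds for all toral diagrams with a generator.
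\end{lemma}

\begin{proof}
We induct on the number $k$ of $\alpha$--curves, which is also the number of $\beta$--curves. If $k=0$, then $X=T^2\times I$. So let $k\geq1$, and suppose $H$ is not reduced.

\underline{Case 1}. A nonempty proper set $A$ of $\alpha$--curves meets only a set $B$ of $\beta$--curves with $|B|=|A|$.

The curves of $A$ miss those of $B^c$. Compress $\Sigma$ downward along $A$ and upward along $B^c$. The resulting surface $S$ has $\chi(S)=\chi(\Sigma)+2k=\chi(\bdy_-X)=0$. It cuts $X$ into a lower part $X_1$ and an upper part $X_2$. The components of $X_1$ are presented by the curves $A^c,B^c$ on $\Sigma$ compressed along $A$. Those of $X_2$ are presented by the curves $A,B$ on $\Sigma$ compressed along $B^c$.

Each component of $X_1$ meets $\bdy_-X$, and each component of $X_2$ meets $\bdy_+X$. So each component of $S$ is crossed once by a properly embedded arc, and cannot be a sphere. Thus $S$ consists of tori. A sphere in $X_i$ bounds a compact submanifold of $X$ missing $\bdy X$, and that submanifold must lie in $X_i$. Hence the smaller diagrams are toral.

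A generator of $H$ pairs $A$ with $B$, so it restricts to generators of the smaller diagrams. Their angle assignments, extended by zero, combine to give one for $H$. Induction and subadditivity finish this case.

\underline{Case 2}. Case 1 does not apply, and $k\geq2$.

Some $\alpha$--curve then has exactly two intersection points $x_1,x_2$, lying on distinct curves $\beta_1,\beta_2$. Slide $\beta_2$ over $\beta_1$ along this $\alpha$--curve, and cancel it against $\beta_1$. The new diagram $H'$ presents $X$. Its intersection pattern is obtained by deleting $x_1,x_2$ and merging $\beta_1$ with $\beta_2$. A generator of $H$ restricts to one of $H'$.

Given an angle assignment for $H'$, let $s_i$ be its sum over the points coming from $\beta_i$. Then $s_1+s_2=\pi$, so setting $\theta_{x_i}=\pi-s_i$ extends it to $H$. Since $\Lambda(s_1)+\Lambda(s_2)=0$, we obtain $\VV(H')\leq\VV(H)$, and induction applies.

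\underline{Case 3}. We have $k=1$, with at most two intersection points.

With one point, the handles cancel. With two, let $\Sigma_0$ be a regular neighborhood of $\alpha\cup\beta$, and $F$ the closure of its complement. The union of $\Sigma_0\times I$ and the handles is a neighborhood of two disks meeting in two points, so it is a solid torus. It meets $\bdy X$ in parallel annuli. Its double along these annuli is Seifert fibered, or is a connected sum of solid tori and copies of $S^2\times S^1$. The rest of $DX$ is $F\times S^1$. So $\vol(X)=0$.
\end{proof}

\begin{lemma}[Optimal angles]\label{lemma:optimal}
Let $H$ be reduced, and let $\theta$ maximize $\VV$. Then all $\theta_x$ lie in $(0,\pi)$, and there are positive numbers $a_i,b_j$ such that $a_i\sin\theta_x=b_j$ for every $x\in\alpha_i\cap\beta_j$.
\end{lemma}

\begin{proof}
Since $H$ is reduced, $\alpha\cup\beta$ is connected, and Hall's marriage theorem puts each intersection point in a generator. Averaging over generators gives an assignment $\theta^+$ with all angles positive. By Milnor's formula, recalled in the next proof, $\VV(\theta^+)$ is a sum of volumes of pyramids. So $\VV(\theta)>0$.

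Call a curve \emph{saturated} if it contains a point with $\theta_x=\pi$. For a point with $\theta_x=0$, let $e(x)\in\{0,1,2\}$ count the saturated curves through it. We have $\Lambda(u)=-\Lambda(\pi-u)=u\log(1/u)+O(u)$. Using the angle sums along saturated curves, we find
\[ \VV\big(\theta+s(\theta^+-\theta)\big)-\VV(\theta)= s\log\frac1s\,\sum_{\theta_x=0}\big(2-e(x)\big)\theta^+_x+O(s). \]
So $e(x)=2$ whenever $\theta_x=0$. If some angle vanished, then by connectedness every curve would be saturated, and $\VV(\theta)$ would be zero. Thus all angles lie in $(0,\pi)$. The last claim is the Lagrange multiplier condition, since $\Lambda'(u)=-\log(2\sin u)$.
\end{proof}

\subsection{Pyramid Decomposition}

Let $H$ be reduced. As above, let $\Sigma_0$ be a regular neighborhood of $\alpha\cup\beta$, and $F$ the closure of its complement. Cap off $\Sigma_0$ with disks. This gives a new diagram, presenting a manifold $\widehat X$. Let $\Gamma\subset\widehat X$ be the vertical arcs through the centers of the caps. We recover $X(H)$ by replacing a neighborhood of $\Gamma$ with $F\times I$.

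\begin{prop}\label{prop:pyramids}
The interior of $\widehat X$ has a hyperbolic cone metric of volume $\VV(H)$, singular only along $\Gamma$. There is a proper 1--Lipschitz function $t$ on it with the following properties.
\begin{enumerate}
\item On each line of $\Gamma$, $t$ is an arclength parameter $z$. Near that line, $t$ is a smooth function of $z$ and $r^2$, where $r$ is distance to the line.
\item For $\pm t$ large, the metric is $dt^2+e^{-2|t|}h_\pm$, where $h_\pm$ is a Euclidean cone metric on $\bdy_\pm\widehat X$.
\end{enumerate}
\end{prop}

\begin{proof}
The capped surface and the cores of the 2--handles form a special spine of $\widehat X$. The dual ideal triangulation has a tetrahedron for each $x\in\alpha_i\cap\beta_j$. Two opposite edges of this tetrahedron are dual to the handles at $\alpha_i$ and $\beta_j$, and the other four lie in $\Gamma$.

The tetrahedra along $\alpha_i$ form a bipyramid around the edge dual to $\alpha_i$. Its apexes lie at $\bdy_-\widehat X$, and its equatorial edges are dual to $\beta$--curves. Cut it along the equator into two pyramids.

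Take $\theta,a_i,b_j$ from Lemma~\ref{lemma:optimal}. In the boundary of upper half space, inscribe a polygon in a circle of radius $a_i$, with sides cutting off arcs of angle $2\theta_x$ in the order given by $\alpha_i$. The side for $x\in\beta_j$ has length $2b_j$. Realize both pyramids as the convex hull of $\infty$ and the vertices of this polygon. The dihedral angle at the base edge for $x$ is $\theta_x$. By Milnor's formula \cite[Chapter~7]{thurston}, the volume is $\sum_{x\in\alpha_i}\Lambda(\theta_x)$. So the total volume is $\VV(H)$.

Glue the two bases by the identity. Side faces that are to be identified belong to the same $\beta_j$, so they have equal widths. Glue them by Euclidean isometries preserving the height $y$. As $y$ is preserved, there is no shearing along any edge. The angle around the edge dual to $\beta_j$ is $2\sum_{x\in\beta_j}\theta_x=2\pi$. So only the vertical edges, which form $\Gamma$, can be singular.

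The function $u=-\log y$ is well defined and 1--Lipschitz. It has the required properties except near $\bdy_+\widehat X$. Near a base vertex, let $\rho$ be the horizontal Euclidean distance to that vertex, and put $s=\log\big(y/(\rho^2+y^2)\big)$. These Busemann functions match under the gluings. So for large $s$ the metric is $ds^2+e^{-2s}h_+$.

As $s\to\infty$, distance to the vertical edge tends to zero. Hence $u-s=\log(1+\rho^2/y^2)\to0$ and $\langle du,ds\rangle\to1$. Let $\chi(s)$ increase smoothly from $0$ to $1$ on a unit interval of large values of $s$, and set $t=(1-\chi)u+\chi s$. Then
\[ dt=w-\mu\,ds,\qquad w=(1-\chi)\,du+\chi\,ds,\qquad \mu=\chi'\,(u-s). \]
On that interval $|w|\leq1$, $\langle w,ds\rangle\geq\frac12$, and $0\leq\mu\leq1$. Therefore $|dt|\leq1$. Finally, near $\Gamma$ we have $u=z+\log\cosh r$ and $s=z-\log\cosh r$, which gives (1).
\end{proof}

\section{Lemmas on Maximal Forms}\label{sec:maximal}

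We will need to replace a Lipschitz function, such as $t$ above, by the solution of an elliptic equation. This section provides that solution. Throughout, $(M,g)$ is a closed connected Riemannian 3--manifold.

\begin{define}\label{def:maximal}
For a smooth closed 1--form $\omega$ with $|\omega|<1$, put
\[ c=1-|\omega|^2,\qquad \nu=c^{-1/2},\qquad \gamma=g-\omega^2,\qquad T=\nabla\omega. \]
We say $\omega$ is \emph{maximal} if $\operatorname{div}(\nu\omega)=0$, or equivalently $\tr_\gamma T=0$.
\end{define}

Locally $\omega=dt$. The graph of $t$ in the Lorentzian product $(M\times\RR,\,g-d\tau^2)$ has induced metric $\gamma$, unit normal $n=\nu(\bdy_\tau+\nabla t)$, and second fundamental form $A=\nu T$. So $\omega$ is maximal exactly when this graph has zero mean curvature. In that case $t$ is harmonic for $\gamma$, with $\gamma$--Hessian $T/c$. Moreover, for a smooth function $f$ and $\zeta=t-f$,
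\begin{equation}\label{eqn:zeta}
|d\zeta|_\gamma^2=|df|^2-1+\nu^2\big(1-\langle\omega,df\rangle\big)^2,\qquad |\Delta_\gamma\zeta|\leq3\nu^2|\nabla^2f|.
\end{equation}

\begin{lemma}[Jacobi inequality]\label{lemma:jacobi}
Let $\omega$ be maximal. Let $Y$ be a parallel vector field on an open subset of $M\times\RR$ with $\langle Y,Y\rangle\leq1$, and let $h=\langle n,Y\rangle$. Wherever $h\geq3$,
\[ \Delta_\gamma\log h\;\geq\;\tfrac13|d\log h|_\gamma^2-C\nu^2, \]
with $C$ depending only on $g$.
\end{lemma}

\begin{proof}
Since $Y$ is Killing, $h$ satisfies the Jacobi equation $\Delta_\gamma h=(|A|^2+\Ric(n,n))h$. Here $|\Ric(n,n)|\leq C\nu^2$. Also $dh=A(Y^\top,\cdot)$, where $|Y^\top|^2=\langle Y,Y\rangle+h^2\leq\frac98h^2$. As $A$ is traceless, its eigenvalues have square at most $\frac23|A|^2$. So $|d\log h|_\gamma^2\leq\frac34|A|^2$, and the claim follows.
\end{proof}

Existence results of the next kind are well known \cite{bartnik, gerhardt}. We include the short proof.

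\begin{lemma}[Existence]\label{lemma:existence}
Every smooth closed 1--form $\omega_0$ with $|\omega_0|<1$ is cohomologous to a maximal one.
\end{lemma}

\begin{proof}
Consider the set of $s\in[0,1]$ for which some $\omega=s\omega_0+d\zeta$ is maximal. It contains $0$. It is open by the implicit function theorem, since the linearization is an elliptic operator in divergence form, invertible on functions of mean zero.

To see that it is closed, we bound $\nu$. Say $|\omega_0|\leq1-\delta$. At a maximum of $\log\nu+k\zeta$, either $\nu<3$, or Lemma~\ref{lemma:jacobi} with $Y=-\bdy_\tau$ and \eqref{eqn:zeta} give
\[ 0\geq\tfrac13k^2(\delta^2\nu^2-1)-C(1+k)\nu^2. \]
For a large fixed $k$, this bounds $\nu$ at the maximum. Since $|d\zeta|\leq2$, it bounds $\nu$ everywhere. The equation is then uniformly elliptic, and the De Giorgi--Nash and Schauder estimates bound all derivatives of $\omega$.
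\end{proof}

\begin{define}\label{def:product}
Let $t_0\colon M\to\RR/L\ZZ$ be 1--Lipschitz. A \emph{product region} for $t_0$ is a nonempty compact 3--dimensional submanifold $Z$, near which $t_0$ is smooth and its gradient is a parallel unit vector field $\bdy_z$, whose flow preserves $Z$.
\end{define}

For $0<\delta<1$, mollifying $t_0$ and applying Lemma~\ref{lemma:existence} gives a maximal form $\omega_\delta$ cohomologous to $(1-\delta)\,dt_0$. On a product region it lines up with $dt_0$.

\begin{lemma}[Alignment]\label{lemma:alignment}
Let $Z$ be a product region, and $\lambda=\omega_\delta(\bdy_z)$. Then $\int_Z(1-\lambda)\,dV=\delta\Vol(Z)$. For each $\eta\in(0,1)$ and all sufficiently small $\delta$,
\[ 1-\lambda\leq\eta+192\sqrt c\quad\text{on } Z. \]
\end{lemma}

\begin{proof}
The flow of $\bdy_z$ preserves volume, so exact forms contribute nothing to $\int_Z\lambda$. This gives the first claim. The same holds on a small metric neighborhood $Z'$ of $Z$, which is also invariant. Fix $\rho$ so that the closed balls of radius $\rho$ centered in $Z$ are embedded in $Z'$.

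On such a ball, centered at $p$, write $\omega_\delta-dt_0=du$ with $u(p)=0$. Then $|du|\leq2$ and $|du|^2\leq2(1-\lambda)$, so $du\to0$ in $L^2$ as $\delta\to0$. By the Arzel\`a--Ascoli theorem, $|u|\leq\epsilon$ on the ball, for some $\epsilon=\epsilon(\delta)>0$ that is independent of $p$ and tends to zero with $\delta$. Define
\[ \zeta=u+\epsilon\big(1-2\operatorname{dist}(p,\cdot)^2/\rho^2\big),\qquad h=\nu\,(1-\eta-\lambda). \]
Then $\zeta(p)=\epsilon$, $\zeta\leq2\epsilon$, and $\zeta\leq0$ on the boundary of the ball. Also $h=\langle n,Y\rangle$ for the parallel field $Y=-\bdy_z-(1-\eta)\bdy_\tau$. Where $h>0$ we have $1-\lambda>\eta$, so for small $\epsilon$, \eqref{eqn:zeta} gives
\[ |d\zeta|_\gamma^2\geq\tfrac12\eta^2\nu^2,\qquad|\Delta_\gamma\zeta|\leq C\epsilon\nu^2. \]

We must show $h(p)\leq192$, so assume $h(p)>0$. Take a maximum point of $h\zeta^6$ on the set where $h$ and $\zeta$ are positive. There $d\log h=-6\,d\zeta/\zeta$. If $h\geq3$ at this point, Lemma~\ref{lemma:jacobi} yields
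\[ 0\geq\zeta^2\Delta_\gamma\log(h\zeta^6)\geq(12-6)|d\zeta|_\gamma^2-C\epsilon^2\nu^2\geq(3\eta^2-C\epsilon^2)\nu^2. \]
This is false for small $\epsilon$. So $h<3$ at the maximum, and $h(p)\leq3\cdot2^6=192$.
\end{proof}

\begin{lemma}[Level sets]\label{lemma:levels}
Let $\omega=dt$ be maximal, where $t$ is a map to a circle. Then each component of a regular level set of $t$ is nonseparating, and $|T|^2/|\omega|$ is integrable over the set where $\omega\neq0$.
\end{lemma}

\begin{proof}
The divergence free field $\nu\nabla t$ has nonzero flux through each such component, which gives the first claim.

For the second, we compute in the metric $\gamma$, in which $\omega$ is harmonic. Put $w=(|\omega|^2+\epsilon)^{1/2}$. As $\nabla\omega$ is symmetric and traceless, $|dw|^2\leq\frac23|\nabla\omega|^2$. Bochner's formula gives
\[ w\Delta w=|\nabla\omega|^2-|dw|^2+\Ric(\omega,\omega)\geq\tfrac13|\nabla\omega|^2-Cw^2. \]
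Divide by $w$, integrate, and let $\epsilon\to0$. The claim follows because $\nabla^\gamma\omega=T/c$ and $\gamma$ is bilipschitz to $g$.
\end{proof}

\section{Calibrated Cone Metrics}\label{sec:cone}

We can now state the main result. Its proof occupies this section.

\begin{theorem}\label{thm:main}
Let $H$ be a toral Heegaard diagram with at least one generator. Then $\vol(X(H))\leq\VV(H)$.
\end{theorem}

Most of the work goes into a statement about smooth metrics. It says that curvature in a product region, however negative, only counts through its integral.

\begin{prop}\label{prop:smooth}
Let $(M,g)$ be a closed connected Riemannian 3--manifold with no nonseparating sphere. Let $Z$ be a product region for a 1--Lipschitz map $t_0\colon M\to\RR/L\ZZ$. Suppose the sectional curvature is at least $-1$ outside $Z$. Then
\[ \vol(M)\leq\Vol(M,g)-\frac14\int_ZR\,dV. \]
\end{prop}

Fix $\delta$ and let $\omega=\omega_\delta=dt$. For a smooth function $\varphi$ on $M$, write $\psi=e^\varphi$ and define
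\[ g_\varphi=\omega^2+\psi^2\gamma. \]
Thus $g_0=g$. Where $\omega=0$ this is a conformal change. Where $|\omega|$ is close to $1$, it is close to a conformal change of the level surfaces alone.

At a given point, take a $g$--orthonormal frame $e_1,e_2,e_3$ with $\omega(e_1)=\omega(e_2)=0$. In this frame $g_\varphi$ is diagonal, with entries $\psi^2,\psi^2,m$, and its volume form is $J\,dV$, where
\[ m=1-c+c\psi^2,\qquad J=\psi^2\sqrt m. \]
Let $k_{ij}$ and $K_{ij}$ be the sectional curvatures of $g$ and $g_\varphi$ on the plane spanned by $e_i,e_j$. Put $d_{ij}=T_{ii}T_{jj}-T_{ij}^2$, and
\[ P=(k_{13}+1)+(k_{23}+1)+c\,(k_{12}+1),\qquad \sigma=d_{13}+d_{23}+c\,d_{12}. \]
The number $\sigma/c$ is the second elementary symmetric function of the eigenvalues of $T$ relative to $\gamma$. These eigenvalues sum to zero, so
\begin{equation}\label{eqn:sigma}
\sigma\leq0.
\end{equation}
This sign is the reason for using maximal forms.

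When $\varphi$ is constant, $\psi^{-2}g_\varphi$ is the metric induced on the graph of $t$ by $g+(\psi^{-2}-1)\,d\tau^2$. The Gauss equation then gives
\begin{equation}\label{eqn:gauss}
K_{12}=\frac1{\psi^2}\Big(k_{12}+\frac{1-\psi^2}m\,d_{12}\Big),\qquad K_{i3}=\frac1m\Big(k_{i3}+\frac{1-\psi^2}m\,d_{i3}\Big).
\end{equation}

When $\varphi$ varies, the curvature has extra terms, linear in $\nabla^2\varphi$ or of degree at most two in $d\varphi$. Rescale the frame to be $g_\varphi$--orthonormal. Then $\frac12\bdy_\varphi g_\varphi=\ps^{}i^2\gamma$ has positive diagonal entries $(\mu_1,\mu_2,\mu_3)=(1,1,c\psi^2/m)$, and the coordinate formula for curvature shows that
\begin{equation}\label{eqn:symbol}
K_{ij}=-(\mu_i\varphi_{jj}+\mu_j\varphi_{ii})+\text{terms of lower order}.
\end{equation}

For any metric $g'$, define the \emph{action}
\[ \EE(g')=\Vol(M,g')-\frac14\int_M(R_{g'}+6)\,dV_{g'}=-\frac14\int_M(R_{g'}+2)\,dV_{g'}. \]

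\begin{lemma}[Action]\label{lemma:action}
For every $\varphi$,
\[ \EE(g_\varphi)\leq\EE(g)-\frac12\int_M\int_0^{\varphi(x)}W(x,s)\,ds\,dV, \]
where, with $\psi=e^s$,
\[ W=\frac{\psi^2}{\sqrt m}\Big(P+(\psi^2-1)\big(3c-\sigma/m\big)\Big). \]
\end{lemma}

\begin{proof}
The integrand of $\EE(g_\varphi)$ has the form $a^{ij}\nabla_{ij}\varphi+b^{ij}\varphi_i\varphi_j+b^i\varphi_i+b$, with coefficients depending on $(x,\varphi)$. Integrate the first term by parts. The third term is the divergence of $\int_0^\varphi b^i(x,s)\,ds$, up to a function of $(x,\varphi)$. Hence
\begin{equation}\label{eqn:BU}
\EE(g_\varphi)=\EE(g)-\frac12\int_M\big(B^{ij}(x,\varphi)\varphi_i\varphi_j+U(x,\varphi)\big)\,dV
\end{equation}
for some symmetric $B$, and some $U$ with $U(x,0)=0$. We identify $B$ and $U$ from the first variation.

In general, $\dot\EE=-\frac14\int\langle G,\dot g'\rangle\,dV_{g'}$, where $G=\frac12(R+2)g'-\Ric$. On a unit vector, $G$ equals one plus the sectional curvature of the orthogonal plane. So in our family, $\dot\EE=-\frac12\int\dot\varphi\,\mathcal W\,dV$, where
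\[ \mathcal W=J\big(\mu_1(K_{23}+1)+\mu_2(K_{13}+1)+\mu_3(K_{12}+1)\big). \]
By \eqref{eqn:symbol}, the second order part of $\mathcal W$ is
\[ -2J\,(\mu_2\mu_3\varphi_{11}+\mu_1\mu_3\varphi_{22}+\mu_1\mu_2\varphi_{33}). \]
By \eqref{eqn:BU}, it is $-2B^{ij}\nabla_{ij}\varphi$. So $B$ is positive definite.

For a constant function $\varphi=s$, \eqref{eqn:BU} gives $\mathcal W=\bdy_sU$, while \eqref{eqn:gauss} gives
\[ \mathcal W=\frac{\psi^2}{\sqrt m}\Big(k_{13}+k_{23}+ck_{12}+\frac{1-\psi^2}m\,\sigma+2m+c\psi^2\Big). \]
Since $2m+c\psi^2=2+c+3c(\psi^2-1)$, this equals $W$.
\end{proof}

The next two lemmas find a metric in the family with scalar curvature nearly $-6$. We write $f_+=\max(f,0)$.

\begin{lemma}[Lower barrier]\label{lemma:barrier}
For each $\epsilon>0$ there is a smooth $\varphi$ with $\int_M(R(g_\varphi)+6)_+\,J\,dV<\epsilon$.
\end{lemma}

\begin{proof}
For constant $\psi\leq1$, \eqref{eqn:gauss} gives
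\[ RJ=2\sqrt m\,k_{12}+\frac{2\psi^2}{\sqrt m}(k_{13}+k_{23})+\frac{2(1-\psi^2)}{m^{3/2}}\big(|\omega|^2d_{12}+\psi^2\sigma\big). \]
Note that $m\geq\max(|\omega|^2,\psi^2)$. By \eqref{eqn:sigma}, $(R+6)_+J$ is at most $C+|T|^2/|\omega|$ where $\omega\neq0$, and at most $C\psi$ elsewhere. This bound is integrable by Lemma~\ref{lemma:levels}.

Where $\omega\neq0$, the level surfaces have Gauss curvature $\kappa=k_{12}+d_{12}/|\omega|^2$. There $(R+6)J\to2|\omega|\kappa$ locally uniformly as $\psi\to0$. This limit does not use maximality. By the coarea formula, $|\omega|\,dV=dA\,dt$.

On each component of a regular level set, solve $\Delta\varphi_*=\kappa-\bar\kappa$ with mean zero, where $\bar\kappa$ is the mean of $\kappa$. The solution depends smoothly on the level. By Lemma~\ref{lemma:levels} the component is not a sphere, so $\bar\kappa\leq0$.

Let $\chi(t)\in[0,1]$ be smooth, with compact support in the set of regular values, and put $\varphi_1=\chi\varphi_*$. In the metric $g_{\varphi_1}$, the level surfaces have curvature form $((1-\chi)\kappa+\chi\bar\kappa)\,dA$. On the support of $\varphi_1$, apply the limit above with $g_{\varphi_1}$ in place of $g$. Off that support, use dominated convergence. We obtain
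\[ \limsup_{s\to-\infty}\int_M\big(R(g_{\varphi_1+s})+6\big)_+J\,dV\leq2\iint(1-\chi)\,\kappa_+\,dA\,dt. \]
The integral of $\kappa_+$ is finite, and almost every value of $t$ is regular. So the right side is less than $\epsilon$ for suitable $\chi$.
\end{proof}

\begin{lemma}[Scalar curvature]\label{lemma:solve}
For each $\epsilon>0$ there is a smooth $\varphi$ with $R(g_\varphi)\geq-6$ and $\Vol(M,g_\varphi)\leq\EE(g_\varphi)+\epsilon$.
\end{lemma}

\begin{proof}
Let $\varphi_-$ be given by Lemma~\ref{lemma:barrier}. Choose a smooth $f>(R(g_{\varphi_-})+6)_+J(\varphi_-)$ with $\int f\,dV<\epsilon$. It suffices to solve
\[ Q(\varphi):=R(g_\varphi)+6-f/J(\varphi)=0. \]
We have $Q(\varphi_-)<0$. Since $c$ is bounded away from zero, \eqref{eqn:gauss} shows that $Q(\varphi_+)>0$ for a large constant $\varphi_+>\max\varphi_-$. By \eqref{eqn:symbol},
\[ Q(\varphi)=-a^{ij}(x,\varphi)\nabla_{ij}\varphi+b(x,\varphi,d\varphi), \]
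with $a$ positive definite and $b$ at most quadratic in $d\varphi$. We use the method of barriers.

Pick a constant $\bar\varphi$ strictly between $\max\varphi_-$ and $\varphi_+$. For large $k$, the operator $Q_0(\varphi)=-\Delta\varphi+k(\varphi-\bar\varphi)$ is also negative at $\varphi_-$ and positive at $\varphi_+$. So is $Q_s=sQ+(1-s)Q_0$ for $s\in[0,1]$. By the maximum principle, a solution of $Q_s=0$ lying between the barriers touches neither. Such solutions have a uniform $C^{1,\mu}$ bound for some $\mu>0$, by the estimates for bounded solutions of uniformly elliptic equations with quadratic gradient growth \cite[Chapter~4]{lu}.

Let $a_s,b_s$ be the coefficients of $Q_s$. Solutions are the fixed points of the compact map of $C^{1,\mu}$ that sends $v$ to the solution $\varphi$ of
\[ -a_s^{ij}(x,v)\nabla_{ij}\varphi+k\varphi=kv-b_s(x,v,dv). \]
For $s=0$ this map is constant, with value $\bar\varphi$. Its Leray--Schauder degree is therefore $1$ on the set of functions strictly between the barriers and in a large ball. The degree does not change with $s$. So $Q=0$ has a solution, which is smooth by elliptic regularity.
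\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
We first estimate $P$. Outside $Z$, the curvature hypothesis gives
\begin{equation}\label{eqn:Pout}
0\leq P\leq\tfrac12(R+6).
\end{equation}
On $Z$, the metric is locally the product of a line and a surface of curvature $R/2$. With $\lambda=\omega(\bdy_z)$, it follows that $P=2+c+\frac12R(1-\lambda^2)$. Hence
\begin{equation}\label{eqn:Pin}
2-|R|(1-\lambda)\leq P\leq3+|R|(1-\lambda).
\end{equation}
Apply Lemma~\ref{lemma:alignment} with $\eta\max|R|\leq1$. For small $\delta$, we get $P\geq1-C\sqrt c\geq-C^2c/4$ on $Z$. So $P\geq-C_1c$ on $Z$, with $C_1$ independent of $\delta$.

Next we bound $\int_0^\varphi W\,ds$ from below, using \eqref{eqn:sigma}. For $s\leq0$ we have $m\geq\psi^2$, so $W\leq e^sP_+$. For $s\geq0$ we have $m\geq1$. Then $W\geq0$ outside $Z$, and on $Z$
\[ W\geq-c\,e^{2s}\big(C_1-3(e^{2s}-1)\big)_+. \]
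Integrating, we find that for every value of $\varphi$,
\[ \int_0^\varphi W\,ds\geq-P_+-\tfrac1{12}C_1^2\,c\,\mathbf 1_Z. \]

Now combine Theorem~\ref{thm:perelman} with Lemmas~\ref{lemma:solve} and~\ref{lemma:action}, and let $\epsilon\to0$. This gives
\[ \vol(M)\leq\int_M\Big(-\frac{R+2}4+\frac{P_+}2\Big)\,dV+\frac{C_1^2}{24}\int_Zc\,dV. \]
Outside $Z$, the first integrand is at most $1$, by \eqref{eqn:Pout}. On $Z$, it is at most $1-\frac14R+\frac12|R|(1-\lambda)$, by \eqref{eqn:Pin}. Finally, $c\leq2(1-\lambda)$ on $Z$, and $\int_Z(1-\lambda)=\delta\Vol(Z)$. Let $\delta\to0$.
\end{proof}

We now pass from smooth metrics to singular ones.

\begin{define}\label{def:cone}
A \emph{cone metric} on a closed 3--manifold, singular along a nonempty link $\Gamma$, is a smooth metric $g$ on the complement of $\Gamma$ with the following property. A neighborhood of each component $\Gamma_i$ carries a flat cone metric $e=dr^2+r^2d\vartheta^2+dz^2$, with cone angle $\Theta_i>0$ and core length $\ell_i$, such that
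\[ |\nabla_e^j(g-e)|=O(r^{2-j}),\qquad j=0,1,2. \]
The holonomy of $e$ along the core may be a rotation.

A \emph{calibration} is a 1--Lipschitz map $t_0$ to some $\RR/L\ZZ$ such that $t_0-z=O(r^2)$ and $|dt_0-dz|=O(r)$ near $\Gamma$, for a suitable choice of the coordinate $z$.
\end{define}

Fermi coordinates show that the condition on $g$ holds along a geodesic of a smooth metric. It therefore also holds along the axis of a smooth rotationally symmetric metric whose total angle has been changed to $\Theta_i$.

\begin{lemma}[Flattening]\label{lemma:flatten}
Let $g$ be a calibrated cone metric with sectional curvature at least $-1$. Then there is another, with the same cone angles and curvature bound, such that near $\Gamma$ the metric is flat and the calibration equals $z$. Its volume and core lengths are as close as we wish to those of $g$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be small and $\eta=1/|\log\epsilon|$. Take a cutoff $\chi(r)$ equal to $0$ for $r\leq\epsilon^2$ and $1$ for $r\geq\epsilon$. Making it a fixed function of $\eta\log r$ ensures that $|r\chi'|+|r^2\chi''|=O(\eta)$. Set
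\[ g'=\chi g+(1-\chi)e,\qquad t'=z+\chi\,(t_0-z). \]
The curvature tensor of $g'$ is $\chi$ times that of $g$, up to $O(\eta)$.

We have $dt'=w+(t_0-z)\,d\chi$, where $w=\chi\,dt_0+(1-\chi)\,dz$. By convexity, $w^2\leq\chi\,dt_0^2+(1-\chi)\,dz^2\leq g'$. Also $(t_0-z)\,d\chi=O(\eta r)\,dr$ and $\langle w,dr\rangle_{g'}=O(r)$. So $|dt'|_{g'}^2\leq1+C\eta r^2$ for $\epsilon^2\leq r\leq\epsilon$, and $|dt'|_{g'}\leq1$ elsewhere.

Let $\tilde\chi$ be a similar cutoff, equal to $1$ on $[\epsilon^2,\epsilon]$ and supported in $[\epsilon^3,\sqrt\epsilon]$. Multiply $g'$ by $1+C\eta r^2\tilde\chi$. This makes $t'$ 1--Lipschitz, and changes the curvature by $O(\eta)$. Finally, rescale the metric and the calibration by $1+O(\eta)$ to restore the curvature bound.
\end{proof}

\begin{theorem}\label{thm:cone}
Let $M$ be a closed connected 3--manifold with no nonseparating sphere. Let $g$ be a calibrated cone metric on $M$ with sectional curvature at least $-1$. Then
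\[ \vol(M)\leq\Vol(M,g)+\tfrac12\sum_i\ell_i\,(\Theta_i-2\pi). \]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lemma:flatten}. In each flat tube, replace the tip of the transverse cone by a smooth rotationally symmetric cap of small area. The cap has total Gauss curvature $2\pi-\Theta_i$. The caps sweep out a product region $Z$ with $\int_ZR\,dV=2\sum\ell_i(2\pi-\Theta_i)$. Now apply Proposition~\ref{prop:smooth}.
\end{proof}

The same argument, with $F$ in place of the caps, gives the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:reduction}, we may assume $H$ is reduced. Take the metric on $\widehat X$ and the function $t$ from Proposition~\ref{prop:pyramids}.

We first make the ends cylindrical. Fix a small $\eta>0$. For $|t|\geq t_1$, replace the factor $e^{-|t|}$ by a function $f(|t|)$ with $f'/f=-\chi$. Here $\chi$ decreases smoothly from $1$ to $0$ on $[t_1,t_1+2/\eta]$, with $|\chi'|\leq\eta$. The extreme sectional curvatures are $-\chi^2$ and $-\chi^2+\chi'$, so they are at least $-1-\eta$. Truncate at $|t|=t_2=t_1+3/\eta$, where the metric is a product. For fixed $\eta$, the modified parts have volume tending to zero as $t_1\to\infty$.

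Double along the boundary, and extend $t$ by $2t_2-t$ on the second copy. This is a 1--Lipschitz map to $\RR/4t_2\ZZ$, which sends each singular circle isometrically onto the target. Near these circles, the metric and $t$ are smooth and rotationally symmetric apart from the cone angle, and the holonomy has no rotation. After a slight rescaling, we have a calibrated cone metric on $D\widehat X$ with curvature at least $-1$. Its volume is as close as we wish to $2\VV(H)$.

Apply Lemma~\ref{lemma:flatten}. The singular circles still have a common length $L$. Remove thin flat tubes around them, and glue in the product $F\times\RR/L\ZZ$, where $F$ has a metric of small area that extends the flat collars. The result is a smooth metric on $DX$, for which $Z=F\times\RR/L\ZZ$ is a product region.

By the Gauss--Bonnet theorem, $\int_ZR\,dV=2L\,(2\pi\chi(F)-\sum\Theta_i)$. The same theorem, applied to $h_-$, gives $2\pi\chi(\bdy_-\widehat X)=\sum(2\pi-\Theta_i)$. Since $\bdy_-X$ is obtained from $\bdy_-\widehat X$ by replacing disks around the cone points with $F$,
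\[ 2\pi\chi(F)-\sum\Theta_i=2\pi\chi(\bdy_-X)=0. \]
As $H$ is toral, $DX$ has no nonseparating sphere. Proposition~\ref{prop:smooth} now gives $2\vol(X)=\vol(DX)\leq2\VV(H)$.
\end{proof}

\section{Volume applications}\label{sec:applications}

To apply Theorem~\ref{thm:main}, we first compare $\VV(H)$ with two simpler quantities.

\begin{lemma}\label{lemma:estimates}
Suppose $N(H)\geq1$, and let $n_j$ be the number of intersection points on $\beta_j$. Then
\[ \VV(H)\leq\sum_j2n_j\Lambda(\pi/n_j)\leq2\pi\sum_j\log n_j,\qquad\VV(H)\leq\frac{\pi^3}4\log N(H). \]
\end{lemma}

\begin{proof}
For fixed $u+v<\pi$, the sum $\Lambda(u)+\Lambda(v)$ is strictly concave in $u$. So $\sum\Lambda(\theta_x)$ along $\beta_j$ is largest when the angles are equal. For $n\geq2$, the inequality $\sin u\geq2u/\pi$ gives $2n\Lambda(\pi/n)\leq2\pi\log(en/4)$. For $n=1$, $\Lambda(\pi)=0$. This proves the first claim.

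For the second, we use Gurvits's form \cite{gurvits} of Schrijver's inequality \cite{schrijver}. If $(n_{ij})$ is a non-negative square matrix and $(p_{ij})$ is doubly stochastic, with support in that of $(n_{ij})$, then
\[ \log\operatorname{per}(n_{ij})\geq\sum_{i,j}\Big(p_{ij}\log\frac{n_{ij}}{p_{ij}}+(1-p_{ij})\log(1-p_{ij})\Big). \]
Take $n_{ij}=|\alpha_i\cap\beta_j|$, so that the permanent is $N(H)$. Put $p_x=\theta_x/\pi$, and let $p_{ij}$ be the sum of $p_x$ over $\alpha_i\cap\beta_j$. The function $-p\log p$ is concave, and $(1-p)\log(1-p)$ is superadditive. Hence
\[ \log N(H)\geq\sum_xb(p_x),\qquad b(p)=-p\log p+(1-p)\log(1-p). \]

It remains to show that $f(p)=\frac{\pi^3}4b(p)-2\Lambda(\pi p)$ has non-negative sum along each curve. We have $f(0)=0$ and $f(1-p)=-f(p)$. For $p=\frac12-u$ with $0<u<\frac12$,
\[ \pi\cot\pi p=\sum_{k\geq0}\frac{2u}{(k+\frac12)^2-u^2}\leq\frac{2u}{\frac14-u^2}\sum_{k\geq0}\frac1{(2k+1)^2}=-\frac{\pi^2}8\,b''(p). \]
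So $f''\leq0$ on $(0,\frac12)$. For $p+q\leq1$,
\[ f(p)+f(q)-f(p+q)=-\int_0^1f''(s)\,w(s)\,ds,\qquad w=\mathbf 1_{[0,p]}*\mathbf 1_{[0,q]}. \]
The function $w$ is unimodal and symmetric about $(p+q)/2\leq\frac12$, so $w(s)\geq w(1-s)$ for $s\leq\frac12$. Thus $f$ is subadditive, and its sum along a curve is at least $f(1)=0$.
\end{proof}

By a \emph{Floer diagram} of a closed manifold $Y$ we mean an ordinary Heegaard diagram, with as many curves of each kind as its genus. A Floer diagram of a nonempty link $K\subset Y$ is a pointed diagram as in \cite{os:links}. Each component of $\Sigma-\alpha$ and of $\Sigma-\beta$ is planar and contains two basepoints, and $K$ is the union of the trivial arcs joining these pairs in the two handlebodies. In both cases, the generators of Definition~\ref{def:angles} form the usual basis of the Floer chain group.

\begin{corollary}\label{cor:floer}
Let $K\subset Y$ be a possibly empty link such that $Y-K$ is hyperbolic of finite volume. For every Floer diagram $H$ with $N(H)\geq1$, we have $\vol(Y-K)\leq\VV(H)$. In particular,
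\[ \vol(Y-K)\leq\frac{\pi^3}4\log N(H)\qquad\text{and}\qquad\vol(Y-K)\leq2\pi\sum_j\log n_j. \]
\end{corollary}

\begin{proof}
We make $H$ toral without changing its curves. If $K$ is empty, take the connected sum of $\Sigma$ with a torus. The new diagram presents $Y\#(T^2\times I)$, so it is toral, and the volume is $\vol(Y)$.

Otherwise, remove a disk around each basepoint. The punctured diagram presents the exterior of $K$, with the new boundary circles as meridians. Join these circles in pairs by annuli, keeping the surface oriented. The resulting diagram presents the exterior of $K$, glued along its boundary to circle bundles over surfaces with boundary and negative Euler characteristic. This manifold is irreducible, has torus boundary, and has volume $\vol(Y-K)$.

Now apply Theorem~\ref{thm:main} and Lemma~\ref{lemma:estimates}.
\end{proof}

Sometimes there is a diagram whose chain complex has no differential. A \emph{strong L--space} is a rational homology sphere $Y$ with a Floer diagram satisfying $N(H)=|H_1(Y)|$ \cite{ll}. A \emph{$(1,1)$--knot} in $S^3$ has a genus one Floer diagram with one curve of each kind. After removing bigons without basepoints, $N(H)$ is the rank of its knot Floer homology \cite{gmm}. Corollary~\ref{cor:floer} gives the following.

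\begin{corollary}\label{cor:homology}
If $Y$ is a hyperbolic strong L--space, then $\vol(Y)\leq\frac{\pi^3}4\log|H_1(Y)|$. If $K$ is a hyperbolic $(1,1)$--knot, then
\[ \vol(S^3-K)\leq2\pi\log\operatorname{rank}\widehat{HFK}(K). \]
\end{corollary}

We return to planar diagrams. A \emph{corner} is one of the four sectors at a crossing.

\begin{corollary}\label{cor:planar}
Let $D$ be any diagram of a hyperbolic link $K\subset S^3$. Discard two adjacent faces, together with their corners. Then
\[ \vol(S^3-K)\leq\max_\theta\,2\sum_x\Lambda(\theta_x), \]
where $\theta$ assigns non-negative angles to the remaining corners, with sum $\pi$ at each crossing and in each remaining face.
\end{corollary}

\begin{proof}
Let $\Sigma$ bound a regular neighborhood of $K$ and its crossing arcs. Let the $\alpha$--curves be the meridians of the crossing arcs, and the $\beta$--curves the boundaries of the remaining faces; compare \cite{os:alternating}. Intersection points correspond to corners. Generators are the Kauffman states of \cite{os:alternating}. They correspond to spanning trees of a checkerboard graph, so one exists.

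The diagram presents the exterior of $K$ together with a meridian circle through the discarded faces. This is the exterior of $K$ glued along a torus to a pair of pants times a circle. It is irreducible, with the same volume as $S^3-K$, so Theorem~\ref{thm:main} applies.
\end{proof}

Let $v_8=8\Lambda(\pi/4)$ be the volume of a regular ideal octahedron. Keeping only the conditions at crossings recovers the familiar bound of $v_8$ per crossing. Keeping only those at faces gives a sum of volumes of regular bipyramids, as in \cite{adams}. Corollary~\ref{cor:planar} imposes both at once.

The lower bounds for homogeneously adequate links now constrain all their Floer diagrams. By \cite[Corollary~5.4]{bmpw}, $\vol(S^3-K)\geq v_8\,\chi_-(\GG'_\sigma)$ under the hypotheses below, where $\GG'_\sigma$ is the reduced state graph and $\chi_-=\max(-\chi,0)$. Since $\exp(4v_8/\pi^3)>1.6$, we obtain the following.

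\begin{corollary}\label{cor:adequate}
Let $K$ be a hyperbolic link with a prime diagram and a homogeneous, adequate state $\sigma$ satisfying the 2--edge loop condition of \cite{bmpw}. Then every Floer diagram of $K$ with a generator has at least $1.6^{\,\chi_-(\GG'_\sigma)}$ generators.
\end{corollary}

\begin{remark}[Sharpness]\label{rmk:sharp}
The Whitehead link complement is glued from one regular ideal octahedron, with two opposite vertices at one cusp and four at the other \cite[Chapter~3]{thurston}. Divide it into four tetrahedra around the axis joining those two vertices. The quadrilaterals separating the cusps form a Heegaard surface, with one curve of each kind and four intersection points. For this diagram, $\VV(H)=v_8$ equals the volume. Its lifts give equality in Theorem~\ref{thm:main} for every finite cover.

The exponential growth of $N(H)$ is also of the right order. A hyperbolic rational homology sphere with injectivity radius at least $\epsilon$ has a triangulation with at most $C_\epsilon\vol(Y)$ faces. This gives a Floer diagram with at most that many $\beta$--curves, each having at most three intersection points. So for these manifolds, the least value of $\log N(H)$ determines the volume up to a factor depending only on $\epsilon$.
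\end{remark}

Finally, Bridgeman proved for certain geodesics that drilling increases volume by at most $\pi$ times the length, and conjectured this in general \cite{bridgeman}. Computed examples show that some hypothesis is needed \cite{agol:drilling}. A calibration is enough.

\begin{corollary}\label{cor:drilling}
Let $\Gamma$ be a geodesic link of total length $\ell$ in a closed hyperbolic 3--manifold $M$. Suppose some 1--Lipschitz map from $M$ to a circle restricts to a local isometry on $\Gamma$. Then
\[ \vol(M-\Gamma)\leq\vol(M)+\pi\ell. \]
\end{corollary}

\begin{proof}
By Bernard's theorem on subsolutions of the Hamilton--Jacobi equation \cite{bernard}, the map is homotopic to a 1--Lipschitz map of class $C^{1,1}$. The new map has the same degrees on $\Gamma$, so it is still a local isometry there. Hence it is a calibration, with all cone angles equal to $2\pi$.

Apply Lemma~\ref{lemma:flatten}, and remove thin flat tubes around $\Gamma$. Take two copies of the result. Join corresponding meridians by rotationally symmetric annuli of small area, each with total Gauss curvature $-4\pi$. This gives a metric on the double of the exterior of $\Gamma$, with a product region satisfying $\int_ZR\,dV=-8\pi\ell$ in the limit. The exterior of a geodesic link is irreducible with incompressible boundary \cite{agol:drilling}, so the double is irreducible. Proposition~\ref{prop:smooth} gives $2\vol(M-\Gamma)\leq2\vol(M)+2\pi\ell$.
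\end{proof}

\end{document}
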